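\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\newcommand{\R}{\mathbf{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[On Hilbert's 17\textsuperscript{th} problem in degree four]
{On Hilbert's 17\textsuperscript{th} problem in degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A positive semidefinite real polynomial of degree $2$ in $n$ variables is a sum of $n+1$ squares. In higher degree one must allow squares of rational functions, and Benoist has asked how their number depends on the degree.

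We show that almost $2n$ squares are needed as soon as the degree is $4$. For every $n\geq 3$, we write down a quartic with integer coefficients that is a sum of $2n-2\lfloor\log_2n\rfloor-3$ squares of polynomials, and is not a sum of fewer squares of rational functions over any formally real field. In each even degree $d\geq 4$, the same lower bound holds for almost every element of a face of the positive semidefinite cone whose dimension is asymptotic to that of the whole cone.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Sums of few squares}\label{parexplicit}

Let $K$ be a formally real field, such as $\QQ$ or $\RR$. The \emph{length} of $f\in K[X_1,\dots,X_n]$ is the least $m$ such that $f$ is a sum of $m$ squares in $K(X_1,\dots,X_n)$, or $\infty$ if there is no such $m$. When $K$ is real closed and $f$ is positive semidefinite, the length is finite by Artin's solution to Hilbert's 17\textsuperscript{th} problem \cite{Artin}, and it is at most $2^n$ by a theorem of Pfister \cite{Pfister17}.

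Lower bounds are delicate because the denominators may have any degree. Cassels \cite{Cassels} proved that $1+X_1^2+\dots+X_n^2$ has length $n+1$. Cassels, Ellison and Pfister \cite{CEP} found a real sextic of length $4$ in two variables, from which one obtains sextics of length $n+2$ in $n\geq 2$ variables. This is the lower bound recorded in \cite[p.~97]{Pfisterbook} and in \cite{Benoist}.

We are going to compute the length of an explicit quartic. Fix $n\geq 3$, set $X_0:=1$, and let $\Lambda$ be the set of integers $k\in\{1,\dots,n\}$ that are not powers of $2$ (in particular $1\notin\Lambda$). For $k\in\Lambda$, let $a$ and $b$ be the smallest and the largest power of $2$ in the binary expansion of $k$, and put
\begin{equation}\label{defindices}
k^*:=2b-1-k,\qquad
c:=\begin{cases}0&\text{if }k=a+b,\\ b&\text{otherwise.}\end{cases}
\end{equation}
We attach to $k$ the two binomials
\begin{equation}\label{defPQ}
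P_k:=X_kX_{k^*}-X_{k-a}X_{k^*+a},\qquad Q_k:=X_kX_c-X_{k-a}X_{c+a}.
\end{equation}
The first ones are $P_3=Q_3=X_3-X_1X_2$, then $P_5=X_2X_5-X_3X_4$ and $Q_5=X_5-X_1X_4$. Define
\begin{equation}\label{deff}
f_n:=P_3^2+\sum_{k\in\Lambda\setminus\{3\}}\Big((2P_k+Q_k)^2+(P_k+2Q_k)^2\Big)\in\ZZ[X_1,\dots,X_n].
\end{equation}
Our main result is that denominators do not save a single square in (\ref{deff}).

\begin{thm}\label{main}
For every $n\geq 3$ and over every formally real field, the quartic $f_n$ has length exactly $2n-2\lfloor\log_2n\rfloor-3$.
\end{thm}

This number exceeds $n+2$ when $n\geq 12$. For instance, $f_{15}$ is a quartic in $15$ variables of length $21$.

\subsection{The role of the degree}

For $d$ even, let $p(n,d)$ be the largest length of a positive semidefinite element of $\RR[X_1,\dots,X_n]$ of degree $\leq d$. The supremum of these numbers over $d$ is the Pythagoras number of $\RR(X_1,\dots,X_n)$. One has $p(n,2)=n+1$ by Cassels' theorem. In two variables, $p(2,4)=3$ by Hilbert \cite{Hilbert} and $p(2,d)=4$ for $d\geq 6$ by \cite{CEP}, so that quartics need no more squares than quadrics do.

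Benoist \cite{Benoist} began the study of $p(n,d)$ in more variables. He proved that $p(n,d)\leq 2^n-1$ if $d\leq 2n-2$, and also if $d=2n$ when $n$ is even, $3$ or $5$. Benoist and Wittenberg \cite{BW} lowered this to $2^{n-1}$ when $d\leq n$ and $n\geq 3$. Both arguments exploit the fact that the double cover of $\PP^n$ attached to a general polynomial of low degree is a Fano variety. In this range there are no holomorphic forms, whereas Colliot-Th\'el\`ene's geometric proof \cite{CTNL} that $p(2,6)=4$ depends on their existence. Theorem \ref{main} shows that long polynomials exist nonetheless:
$$p(n,d)\geq 2n-2\lfloor\log_2n\rfloor-3\quad\text{for all even }d\geq 4.$$
The same bound follows for the Pythagoras number, but the point of the theorem is that the degree is the smallest possible (see \S\ref{Remarks}).

The polynomial $f_n$ belongs to a very large family of long polynomials. Let $\Pi_{n,d}$ be the cone of positive semidefinite elements of $\RR[X_1,\dots,X_n]$ of degree $\leq d$.

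\begin{thm}\label{generic}
Fix an even integer $d\geq 4$. For every $n\geq 3$, there is a face $\Phi_{n,d}$ of $\Pi_{n,d}$ with the following properties.
\begin{enumerate}[(i)]
\item Outside a countable union of proper algebraic subsets of the linear span of $\Phi_{n,d}$, all elements of $\Phi_{n,d}$ have length $\geq 2n-2\lfloor\log_2n\rfloor-3$.
\item The ratio $\dim\Phi_{n,d}/\dim\Pi_{n,d}$ tends to $1$ as $n\to\infty$.
\end{enumerate}
\end{thm}

The upper bounds of \cite{Benoist,BW} are first proven for smooth hypersurfaces over arbitrary real closed fields. Our lower bound persists in that setting. Recall that the \emph{level} of a field is the least $s$ such that $-1$ is a sum of $s$ squares in it. When finite, it is a power of $2$ \cite{PfisterStufe}.

\begin{thm}\label{smooth}
Let $\R$ be a non-archimedean real closed field, let $n\geq 3$, and let $d\geq 4$ be even. There is a positive definite form $G\in\R[X_0,\dots,X_n]$ of degree $d$, defining a smooth hypersurface in $\PP^n_{\R}$, such that:
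\begin{enumerate}[(i)]
\item $G(1,X_1,\dots,X_n)$ has length $\geq 2n-2\lfloor\log_2n\rfloor-3$.
\item The function fields of the hypersurface $\{G=0\}$ and of the double cover $\{Z^2+G=0\}$ have level $\geq n-\lfloor\log_2n\rfloor-1$.
\end{enumerate}
\end{thm}

Taking $d=4$ and $n=2^r+r+2$ with $r\geq 3$, we get a smooth quartic hypersurface of dimension $2^r+r+1$ without $\R$-points whose function field has level $\geq 2^{r+1}$. For the Fermat quartic of the same dimension, the level is $\leq n$, hence $\leq 2^r$. So the level varies among smooth positive definite quartics over $\R$, in arbitrarily large dimension.

We prove no general upper bound, and we do not determine $p(n,4)$. Moreover, our examples over $\RR$ all have real zeros, and we leave the following question open.

\begin{quest}\label{qdefinite}
Does Theorem \ref{smooth} hold over $\RR$ when $d=4$?
\end{quest}

\subsection{Strategy of the proof}

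The obstruction that we use is concentrated along the real zeros. Suppose that a sum of $m$ squares $f$ vanishes on a real rational subvariety $W$ of codimension $N$. The Hessian of $f$ in the normal directions is a quadratic form $q$ of dimension $N$ over $\RR(W)$. The subform theorem of Cassels and Pfister embeds $q$ in the form $Y_1^2+\dots+Y_m^2$. Over $\CC(W)$, the latter vanishes on a subspace of dimension $\lfloor m/2\rfloor$. Hence $m\geq 2N-1$ if $q$ stays anisotropic over $\CC(W)$. Such links between sums of squares of linear forms and isotropy are the subject of work of Baeza, Leep, O'Ryan and Prieto \cite{BLOP} and of Becher and Leep \cite{BL}.

It remains to find a positive semidefinite quartic whose Hessian is anisotropic over $\CC(W)$, with $W$ as small as possible. We take for $W$ a projection of the Segre variety $(\PP^1)^e$, where $e$ is about $\log_2n$. The use of Segre coordinates and monomial orders to realize monomial quadratic forms as initial terms of quartics is due to B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ}, in their work on stable irrationality (see also Hotchkiss \cite{Hotchkiss} for degree $\geq 5$). We use none of their results, but our construction is of the same kind.

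Here the quartic must be a sum of exactly $2N-1$ real squares, and all $N$ normal directions must contribute. The indices in (\ref{defindices}) are chosen so that the products $P_kQ_k$ give $N$ distinct square classes on $W$. These products are indefinite. Positivity and anisotropy are reconciled by the congruence $(2P+Q)^2+(P+2Q)^2\equiv 3PQ$ modulo $5$.

\subsection{Structure of the paper}

Section \ref{s1} collects what we need about quadratic forms. Section \ref{s2} introduces $W$, and bounds the length of a polynomial in terms of its Hessian along $W$. In Section \ref{s3}, we prove that the Hessian of $f_n$ is anisotropic. The three theorems are deduced in Section \ref{s4}.

\section{Quadratic forms over function fields}\label{s1}

In this section, $T=(T_0,\dots,T_{e-1})$ and $Y=(Y_1,\dots,Y_N)$ are tuples of indeterminates. For $\mu\in\ZZ^e$, we write $T^{\mu}$ for the monomial with exponent $\mu$. We denote by $m\times\langle 1\rangle$ the quadratic form given by the sum of $m$ squares.

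\subsection{Real valuations}

The following lemma is standard; compare \cite[\S 6.2]{Benoist}.

\begin{lem}\label{realval}
Let $v$ be a valuation on a field $L$ whose residue field $\kappa$ is formally real. If $g\in L$ is a sum of $m$ squares and $v(g)=0$, then the residue of $g$ is a sum of $m$ squares in $\kappa$.
\end{lem}

\begin{proof}
Write $g=\sum_{i=1}^mh_i^2$, with $v(h_1)$ minimal among the $v(h_i)$. If $v(h_1)<0$, the identity $g/h_1^2=1+\sum_{i\geq 2}(h_i/h_1)^2$ expresses $-1$ as a sum of squares in $\kappa$, which is impossible. So all the $h_i$ lie in the valuation ring, and we may take their residues.
\end{proof}

\subsection{The length of a quadratic form}

We recall the subform theorem of Cassels and Pfister (\cite{PfisterMult}, see also \cite[Chapter IX, Theorem 2.8]{Lam}).

\begin{thm}\label{subform}
Let $\varphi$ and $q$ be nondegenerate quadratic forms over a field $L$ of characteristic $\neq 2$, with $\varphi$ anisotropic and $q$ of dimension $N$. If $\varphi$ represents $q(Y)$ over $L(Y)$, then $q$ is isometric to a subform of $\varphi$.
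\end{thm}

\begin{prop}\label{doubling}
Let $L$ be a formally real field, and let $q$ be a quadratic form of dimension $N$ over $L$ that is anisotropic over $L(\sqrt{-1})$. If $q(Y)$ is a sum of $m$ squares in $L(Y)$, then $m\geq 2N-1$.
\end{prop}

\begin{proof}
The forms $q$ and $m\times\langle 1\rangle$ are anisotropic over $L$, hence nondegenerate. By Theorem \ref{subform}, $q$ is the restriction of $m\times\langle 1\rangle$ to a subspace $E\subset L^m$ of dimension $N$. Put $L':=L(\sqrt{-1})$ and let $(u_j)$ be the standard basis of $(L')^m$. The vectors $u_{2j-1}+\sqrt{-1}\,u_{2j}$ span a subspace of dimension $\lfloor m/2\rfloor$ on which $m\times\langle 1\rangle$ vanishes. This subspace meets $E\otimes_LL'$ trivially, because $q$ is anisotropic over $L'$. Therefore $N+\lfloor m/2\rfloor\leq m$, which means that $m\geq 2N-1$.
\end{proof}

\subsection{Isotropy in families}

\begin{lem}\label{families}
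Let $A$ be a commutative ring, and let $q$ be a quadratic form in $Y$ with coefficients in $A[T]$. There are closed subsets $(Z_D)_{D\geq 0}$ of $\Spec(A)$ with the following property. For every morphism from $A$ to an algebraically closed field $C$, the form $q$ is isotropic over $C(T)$ if and only if the image of $\Spec(C)\to\Spec(A)$ lies in some $Z_D$.
\end{lem}

\begin{proof}
After clearing denominators, an isotropic vector is a nonzero $N$-tuple $y$ of polynomials in $T$, of degree $\leq D$ for some $D$. The condition $q(y)=0$ is a system of homogeneous quadratic equations over $A$ in the coefficients of $y$. It defines a closed subscheme of a projective space over $A$. Its image $Z_D$ in $\Spec(A)$ is closed, and has the required property by the Nullstellensatz.
\end{proof}

\subsection{Triangular forms}

We make $\ZZ^e$ a totally ordered group by declaring a nonzero vector to be positive if its last nonzero coordinate is positive. The next lemma is a variant of Springer's classical criterion for diagonal forms \cite{Springer}.

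\begin{lem}\label{triangular}
Let $C$ be a field, and let $\mu_1<\dots<\mu_N$ be elements of $\ZZ^e$ that are pairwise distinct modulo $2\ZZ^e$. For $1\leq j\leq N$, let $r_j\in C[Y_1,\dots,Y_j]$ be a quadratic form in which the coefficient of $Y_j^2$ is nonzero. Then $q:=\sum_{j=1}^NT^{\mu_j}r_j$ is anisotropic over $C(T)$.
\end{lem}

\begin{proof}
Let $v:C(T)^*\to\ZZ^e$ be the valuation that sends a nonzero polynomial to its smallest exponent. Let $y\in C(T)^N$ be nonzero. For the indices $j$ such that $y_j\neq 0$, set $w_j:=\mu_j+2v(y_j)$. These elements are distinct modulo $2\ZZ^e$, so their minimum is reached at a unique index $j_0$.

Expand $q(y)$ as a sum of terms $\gamma T^{\mu_j}y_iy_l$, with $\gamma\in C$ and $i\leq l\leq j$. Each nonzero term satisfies
$$2v(\gamma T^{\mu_j}y_iy_l)=w_i+w_l+(\mu_j-\mu_i)+(\mu_j-\mu_l)\geq 2w_{j_0},$$
with equality if and only if $i=l=j=j_0$. By hypothesis, the term with these indices is nonzero. It is the only term of minimal valuation, so $q(y)\neq 0$.
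\end{proof}

\section{Sums of squares and Hessians}\label{s2}

\subsection{A subvariety of logarithmic dimension}\label{parW}

From now on, we fix $n\geq 3$ and keep the notation of \S\ref{parexplicit}. We set
$$e:=\lfloor\log_2n\rfloor+1\qquad\text{and}\qquad N:=|\Lambda|=n-e,$$
so that $2N-1=2n-2\lfloor\log_2n\rfloor-3$. For $0\leq k<2^e$, let $[k]\in\{0,1\}^e\subset\ZZ^e$ be the vector of binary digits of $k$: its coordinate of index $i\in\{0,\dots,e-1\}$ is the digit of $2^i$.

Let $W\subset\mathbb{A}^n$ be the image of the morphism $\mathbb{A}^e\to\mathbb{A}^n$ given by $X_k=T^{[k]}$. Since $X_{2^i}=T_i$, this morphism is a closed immersion, and the $X_k$ with $k\in\Lambda$ are coordinates in the normal directions.

Introduce indeterminates $\varepsilon$ and $Y=(Y_k)_{k\in\Lambda}$, and put $Y_k:=0$ if $k\in\{0,\dots,n\}\setminus\Lambda$. Over any commutative ring $A$, define a morphism of $A$-algebras
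$$\theta:A[X_1,\dots,X_n]\to A[T,Y,\varepsilon],\qquad \theta(X_k):=T^{[k]}(1+\varepsilon Y_k).$$
This formula also holds for $X_0=1$. We say that $f\in A[X_1,\dots,X_n]$ is \emph{singular along $W$} if $f$ and its first partial derivatives become zero under the substitution $X_k=T^{[k]}$. In this case, Taylor's formula gives
\begin{equation}\label{defHessian}
\theta(f)\equiv\varepsilon^2q_f(Y)\pmod{\varepsilon^3}
\end{equation}
for a unique quadratic form $q_f$ in the $N$ variables $Y$, with coefficients in $A[T]$. We call $q_f$ the \emph{Hessian} of $f$ along $W$. It depends linearly on $f$.

\subsection{From the polynomial to its Hessian}

\begin{prop}\label{Hessianbound}
Let $K$ be a formally real field with algebraic closure $\overline{K}$, and let $f\in K[X_1,\dots,X_n]$ be singular along $W$. If $q_f$ is anisotropic over $\overline{K}(T)$, then $f$ has length $\geq 2N-1$.
\end{prop}

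\begin{proof}
The $n+1$ elements $\theta(X_1),\dots,\theta(X_n),\varepsilon$ generate the field $K(T,Y,\varepsilon)$, which has transcendence degree $n+1$ over $K$. They are thus algebraically independent, and $\theta$ extends to an embedding of $K(X_1,\dots,X_n)$ in $K(T,Y,\varepsilon)$.

Suppose that $f$ is a sum of $m$ squares of rational functions. Then $\varepsilon^{-2}\theta(f)$ is a sum of $m$ squares in $K(T,Y,\varepsilon)$. By (\ref{defHessian}), and since $q_f\neq 0$, its $\varepsilon$-adic valuation is $0$ and its residue is $q_f(Y)$. The residue field $K(T,Y)$ is formally real, so Lemma \ref{realval} shows that $q_f(Y)$ is a sum of $m$ squares in $K(T,Y)$. As $K(T)(\sqrt{-1})\subset\overline{K}(T)$, Proposition \ref{doubling} applies with $L=K(T)$ and gives $m\geq 2N-1$.
\end{proof}

\section{An anisotropic Hessian}\label{s3}

The goal of this section is Proposition \ref{anisotropic}. Whenever $k\in\Lambda$ is given, the letters $a$, $b$, $c$ and $k^*$ have the meaning of \S\ref{parexplicit}. We write $c(k)$ for $c$ if several indices are involved.

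\subsection{Linearization of the binomials}

Let $k\in\Lambda$, so that $a<b$. Up to the position of $b$, the digits of $k^*$ are complementary to those of $k$:
\begin{equation}\label{complement}
[k]+[k^*]=[2b-1].
\end{equation}
In particular, neither $a$ nor $b$ occurs in the binary expansion of $k^*$, and $k^*+a<b$. The power $a$ does not occur in $c\in\{0,b\}$ either. The five integers
\begin{equation}\label{others}
k^*,\quad k^*+a,\quad k-a,\quad c,\quad c+a
\end{equation}
lie in $\{0,\dots,k-1\}$, so the binomials (\ref{defPQ}) are well defined. For $j\in\{k^*,c\}$, we have $[k]+[j]=[k-a]+[j+a]$. Hence $P_k$ and $Q_k$ vanish on $W$, and
\begin{equation}\label{linearization}
\theta(P_k)\equiv\varepsilon T^{[k]+[k^*]}L_k,\qquad
\theta(Q_k)\equiv\varepsilon T^{[k]+[c]}M_k\pmod{\varepsilon^2},
\end{equation}
where
$$L_k:=Y_k+Y_{k^*}-Y_{k-a}-Y_{k^*+a},\qquad M_k:=Y_k+Y_c-Y_{k-a}-Y_{c+a}.$$
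The products $P_k^2$, $P_kQ_k$ and $Q_k^2$ are therefore singular along $W$, and so is $f_n$. By (\ref{linearization}), the Hessian of $P_kQ_k$ is $T^{\mu(k)}L_kM_k$, where
\begin{equation}\label{defmu}
\mu(k):=2[k]+[k^*]+[c]=[k]+[2b-1]+[c].
\end{equation}
The second equality is a consequence of (\ref{complement}).

\subsection{The exponents}

The next two lemmas verify the hypotheses of Lemma \ref{triangular}.

\begin{lem}\label{distinct}
The vectors $\mu(k)$, for $k\in\Lambda$, are pairwise distinct modulo $2\ZZ^e$.
\end{lem}

\begin{proof}
Set $\sigma(k):=k^*+c$. Since $k^*<b$ and $c\in\{0,b\}$, we have $[k^*]+[c]=[\sigma(k)]$, so that $\mu(k)\equiv[\sigma(k)]$ modulo $2\ZZ^e$. We must show that $\sigma(k)$ determines $k$. Let $z$ be the number of zeros below the leading digit in the binary expansion of $\sigma(k)$, with $z:=0$ if $\sigma(k)=0$. There are three cases.
\begin{enumerate}[(i)]
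\item If $k=a+b$ and $b=2a$, then $\sigma(k)=a-1$ and $z=0$. Here $k=3(\sigma(k)+1)$.
\item If $k=a+b$ and $b>2a$, then $\sigma(k)=b-1-a$ and $z=1$. The leading digit of $\sigma(k)$ is that of $b/2$, and the zero below it is the digit of $a$. This determines $a$ and $b$, hence $k$.
\item If $k\neq a+b$, then $\sigma(k)=b+k^*$, whose leading digit is that of $b$. The zeros below it are at the positions of the nonzero digits of $k-b$, so $z\geq 2$. Here $k=3b-1-\sigma(k)$.
\end{enumerate}
The value of $z$ tells which case occurs, and in each case $\sigma(k)$ determines $k$.
\end{proof}

\begin{lem}\label{ordered}
Let $k\in\Lambda$, and let $j\in\Lambda$ be one of the five integers (\ref{others}). Then $\mu(j)<\mu(k)$.
\end{lem}

\begin{proof}
Write $b=2^h$. By (\ref{defmu}), the last nonzero coordinate of $\mu(k)$ is positive and has index $h$. If $j<b$, the coordinates of $\mu(j)$ of index $\geq h$ vanish, so $\mu(j)<\mu(k)$.

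Suppose that $j\geq b$. Then $j>b$, because $b\notin\Lambda$. This forces $k\neq a+b$ and $j\in\{k-a,b+a\}$. The largest power of $2$ in the expansion of $j$ is again $b$, and (\ref{defmu}) gives
$$\mu(k)-\mu(j)=([k]-[j])+([b]-[c(j)]).$$
Both summands have nonnegative coordinates, and the first one is nonzero. Hence $\mu(j)<\mu(k)$.
\end{proof}

\subsection{Reduction modulo $5$}

\begin{prop}\label{anisotropic}
For every algebraically closed field $C$ of characteristic $0$, the Hessian $q_{f_n}$ is anisotropic over $C(T)$.
\end{prop}

\begin{proof}
We have $P_3^2=P_3Q_3$ and
$$(2P_k+Q_k)^2+(P_k+2Q_k)^2=5P_k^2+8P_kQ_k+5Q_k^2.$$
Taking Hessians over $\ZZ$ and reducing modulo $5$, we obtain
\begin{equation}\label{modfive}
q_{f_n}\equiv T^{\mu(3)}L_3M_3+3\sum_{k\in\Lambda\setminus\{3\}}T^{\mu(k)}L_kM_k\pmod 5.
\end{equation}
By Lemma \ref{distinct}, the $\mu(k)$ are distinct modulo $2\ZZ^e$. Order $\Lambda$ by increasing values of $\mu$. By Lemma \ref{ordered}, each of $L_k$ and $M_k$ is the sum of $Y_k$ and of a linear combination, with constant coefficients, of earlier variables. So $L_kM_k$ only involves $Y_k$ and earlier variables, and its coefficient of $Y_k^2$ is $1$. Lemma \ref{triangular} now shows that (\ref{modfive}) is anisotropic over $\overline{\FF}_5(T)$.

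Apply Lemma \ref{families} to $A=\ZZ$ and $q=q_{f_n}$. None of the closed subsets $Z_D\subset\Spec(\ZZ)$ contains the prime $5$, so none of them contains the generic point. This proves the proposition.
\end{proof}

\subsection{Remarks}\label{Remarks}

For $n=7$, the right-hand side of (\ref{modfive}) is
\begin{align*}
T_0^2T_1^2\,Y_3^2&+3T_0^2T_1T_2^2\,(Y_5-Y_3)Y_5+3T_0T_1^2T_2^2\,(Y_6-Y_3)Y_6\\
&+3T_0^2T_1^2T_2^3\,(Y_7-Y_6)(Y_7-Y_6-Y_5).
\end{align*}
The four monomials have square classes $1$, $T_1$, $T_0$ and $T_2$.

If the degree is allowed to grow, the construction of this section is not needed. The diagonal form with coefficients $\prod_{i\in I}(1+T_i^2)$, for $I\subset\{0,\dots,e-1\}$, is anisotropic over $\CC(T)$ by Springer's criterion, applied to the parameters $T_i-\sqrt{-1}$. Proposition \ref{doubling} then directly gives a polynomial of degree $2e+2$ in $2^e+e$ variables of length $\geq 2^{e+1}-1$.

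The logarithmic term cannot be removed by choosing another subvariety $W$. If $W$ has dimension $e$, an anisotropic form over $\CC(W)$ has dimension $\leq 2^e$ by the Tsen--Lang theorem \cite{Lang}. An anisotropic Hessian thus requires $n-e\leq 2^e$, hence $e\geq\log_2n-1$. Up to an additive constant, quartics achieve the best bound that this method gives in any degree.

\section{Proof of the main theorems}\label{s4}

\subsection{The explicit quartic}

\begin{proof}[Proof of Theorem \ref{main}]
Formula (\ref{deff}) expresses $f_n$ as a sum of $2N-1$ squares of polynomials of degree $\leq 2$. Since $P_3$ has degree $2$, the degree of $f_n$ is $4$. By Propositions \ref{Hessianbound} and \ref{anisotropic}, its length over any formally real field is $\geq 2N-1$.
\end{proof}

Any partial sum of a shortest representation is itself a shortest representation. Consequently, every integer between $1$ and $2N-1$ is the length of a quartic in $n$ variables.

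\subsection{The generic case}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $\Phi_{n,d}$ be the set of elements of $\Pi_{n,d}$ that vanish on $W(\RR)$. It is a face of $\Pi_{n,d}$, and it contains $f_n$. Let $V$ be its linear span.

An element of $\Phi_{n,d}$ has a minimum at every point of $W(\RR)\simeq\RR^e$, so its first derivatives vanish there. Hence all elements of $V$ are singular along $W$. As $f\mapsto q_f$ is linear, the Hessians of the elements of $V$ are the specializations of one quadratic form with coefficients in $A[T]$, where $A$ is the ring of polynomial functions on $V$. By Lemma \ref{families}, the set of $f\in V$ such that $q_f$ is isotropic over $\CC(T)$ is a countable union of algebraic subsets of $V$. These subsets are proper, since they do not contain $f_n$ by Proposition \ref{anisotropic}. Assertion (i) now follows from Proposition \ref{Hessianbound}.

To prove (ii), write $d=2\delta$ and let $S_j$ be the space of real polynomials in $X_1,\dots,X_n$ of degree $\leq j$. The restriction to $W$ of an element of $S_\delta$ has degree $\leq\delta$ in each $T_i$. So the kernel $I\subset S_\delta$ of this restriction has a complement $U$ of dimension $\leq(\delta+1)^e$. For $g,h\in I$, the identity $4gh=(g+h)^2-(g-h)^2$ shows that $gh\in V$. Since $S_d$ is spanned by products of two elements of $S_\delta$, the quotient $S_d/V$ is spanned by the products of an element of $U$ and an element of $S_\delta$. Using $2^e\leq 2n$, we get
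$$\dim(S_d/V)\leq(\delta+1)^e\binom{n+\delta}{\delta}\leq(2n)^{\log_2(\delta+1)}\binom{n+\delta}{\delta}.$$
As $\delta\geq 2$, we have $\log_2(\delta+1)<\delta$, so the right-hand side is $o(n^d)$. Since $\dim\Phi_{n,d}=\dim V$ and $\dim\Pi_{n,d}=\dim S_d=\binom{n+d}{d}$, this proves (ii).
\end{proof}

The convex cone $\Phi_{n,d}$ has nonempty interior in $V$, whereas the exceptional set is meagre and has Lebesgue measure zero in $V$.

\subsection{A specialization argument}

To pass from lengths to levels, we use Knebusch's norm theorem \cite[Theorem 4.2]{Knebusch}, in the following form.

\begin{thm}\label{norm}
Let $\varphi$ be an anisotropic quadratic form over a field $K$ of characteristic $\neq 2$. Let $g\in K[X_1,\dots,X_n]$ be irreducible, with leading coefficient $1$ for the lexicographic order. If $\varphi$ is hyperbolic over the function field of $\{g=0\}$, then $g\varphi\simeq\varphi$ over $K(X_1,\dots,X_n)$.
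\end{thm}

\begin{proof}[Proof of Theorem \ref{smooth}]
Let $\mathcal{O}\subset\R$ be the convex hull of $\ZZ$. It is a valuation ring whose residue field $\kappa$ is formally real. Since $\R$ is non-archimedean, the maximal ideal of $\mathcal{O}$ contains an element $t>0$, which is transcendental over $\QQ$. Set
$$g:=f_n+t\,(1+X_1^d+\dots+X_n^d),$$
and let $G$ be the homogenization of $g$, where $X_0$ now denotes the homogenizing variable. The form $G$ is positive definite of degree $d$. Its discriminant is a polynomial in $t$ with rational coefficients, whose leading coefficient is the discriminant of the Fermat form. It is therefore nonzero, and $\{G=0\}$ is smooth.

Extend the valuation of $\R$ to $\R(X_1,\dots,X_n)$ by assigning to a polynomial the least valuation of its coefficients. The residue field is $\kappa(X_1,\dots,X_n)$, and $g$ is a unit with residue $f_n$. By Lemma \ref{realval}, the length of $g$ over $\R$ is at least the length of $f_n$ over $\kappa$, which is $2N-1$ by Theorem \ref{main}. This proves (i).

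The smooth hypersurface $\{G=0\}$ has positive dimension, so $g$ is irreducible. Let $s$ be the level of its function field. The equation $g=0$ shows that $s$ is finite, so $s$ is a power of $2$ and $\varphi:=2s\times\langle 1\rangle$ is a Pfister form. This form is anisotropic over $\R$. Over the function field of $\{g=0\}$ it is isotropic, hence hyperbolic \cite[Chapter X, Theorem 1.7]{Lam}. The lexicographic leading coefficient of $g$ is that of $X_1^d$. It is positive, hence a square in $\R$. Theorem \ref{norm} thus gives $g\varphi\simeq\varphi$ over $\R(X_1,\dots,X_n)$, and $g$ is a sum of $2s$ squares there. By (i), we have $2s\geq 2N-1$, that is $s\geq N$.

Finally, let $s'$ be the level of the function field of the double cover $\{Z^2+G=0\}$, which is finite because $g$ is a sum of squares. This variety is smooth. Its local ring at the generic point of the ramification divisor is a discrete valuation ring, whose residue field is the function field of $\{G=0\}$. A nontrivial zero of $(s'+1)\times\langle 1\rangle$ over the fraction field can be scaled so that it reduces to a nontrivial zero over the residue field. Hence $s'\geq s\geq N$, which proves (ii).
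\end{proof}

For a real parameter $t>0$, one only gets a statement about denominators. Fix $D\geq 0$, and consider the real polynomials $f$ of degree $\leq d$ such that $h^2f$ is a sum of $2N-2$ squares of polynomials for some nonzero $h$ of degree $\leq D$. They form a closed set, as one sees by normalizing $h$ and extracting convergent subsequences, and this set does not contain $f_n$. So the degrees of the denominators in such representations of $g$, if these exist, tend to infinity as $t\to 0$. This does not answer Question \ref{qdefinite}.

\end{document}
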